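\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{thm}{section}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\drev}{\delta^+_{\mathrm{rev}}}
\newcommand{\dpos}{\delta^+_{\mathrm{pos}}}

\begin{document}
\title[Minimal dilatations and the silver ratio]{Minimal dilatations on nonoriented surfaces of large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every sufficiently large odd genus, we find the minimal dilatation of an orientation-reversing pseudo-Anosov map with orientable invariant foliations on a closed surface. The normalised minima tend to the silver ratio in odd genus and stay bounded away from it in even genus. This proves one conjecture of Liechti and Strenner, and two more in all but finitely many genera. We obtain the same dichotomy on nonorientable surfaces, for maps preserving the orientation of an invariant foliation. The main tool is a product formula over maximal rectangles, which excludes short periodic orbits however many singularities there are.
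\end{abstract}
\maketitle

\section{Introduction}
A pseudo-Anosov map stretches one measured foliation and shrinks another by a factor $\lambda>1$, its \emph{dilatation}. This article concerns the least dilatation of maps which have an orientable invariant foliation and a nonorientable mapping torus. Let $\drev(S_g)$ be the minimal dilatation among orientation-reversing pseudo-Anosov maps with orientable invariant foliations on the orientable closed surface $S_g$ of genus~$g$.

\begin{thm}\label{limits}
The sequence $\drev(S_g)^g$ does not converge. More precisely,
\begin{enumerate}
\item[(a)] $\lim_{k\to\infty}\drev(S_{2k-1})^{2k-1}=1+\sqrt2$,
\item[(b)] $\liminf_{k\to\infty}\drev(S_{2k})^{2k}>1+\sqrt2$.
\end{enumerate}
\end{thm}

In odd genus we obtain the exact value.

\begin{thm}\label{exact}
For all sufficiently large $k$, the number $\drev(S_{2k-1})$ is the largest real root of $x^{4k}-x^{2k+1}-x^{2k-1}-1$, and $\drev(S_{2k})>\drev(S_{2k-1})$.
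\end{thm}

On the nonorientable closed surface $N_g$, let $\dpos(N_g)$ be the minimal dilatation among pseudo-Anosov maps which have an orientable invariant foliation and preserve its orientation.

\begin{thm}\label{nonor}
For all sufficiently large $k$, the number $\dpos(N_{2k})$ is the largest real root of $x^{2k-1}-x^k-x^{k-1}-1$. Furthermore,
\[\lim_{k\to\infty}\dpos(N_{2k})^{2k}=3+2\sqrt2<\liminf_{k\to\infty}\dpos(N_{2k+1})^{2k+1}.\]
\end{thm}

\subsection*{Motivation}
Liechti and Strenner showed that minimal Penner dilatations on $N_g$ have different limits in even and odd genus~\cite{LSP}. They suggested that this persists for normalised dilatations beyond Penner's construction. In~\cite{LS}, they computed $\drev(S_g)$ for odd $g\le11$, treated $N_g$ for even $g\le 20$ and $g=5,7$, and stated precise conjectures.

Theorem~\ref{limits}(a) is Conjecture~1.8 of~\cite{LS}, and Theorem~\ref{exact} gives Conjectures~1.5 and~1.6 for large~$k$. Theorem~\ref{nonor} gives Conjectures~1.2 (for large~$k$), 1.7 and~1.9 for maps preserving the orientation of the foliation. Two things remain open: our threshold for $k$ is not explicit, and we do not treat maps of $N_g$ which reverse the orientation of the foliation.

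\subsection*{Closed versus fully-punctured surfaces}
The closest earlier result is due to Lanneau, Liechti and Tsang~\cite{LLT}, who build on McMullen~\cite{McC} and Hironaka and Tsang~\cite{HT}. They prove $\lambda^{|\chi|}\ge3+2\sqrt2$ for orientation-reversing maps all of whose singularities are punctures, provided that $|\chi|\ge4$ and there are at least two orbits of punctures. In our setting, puncturing the singularities can double~$|\chi|$, so this loses a factor of up to two in $\log\lambda$. The Mahler measure bound of Borwein, Hare and Mossinghoff~\cite{BHM} gives $\drev(S_g)^g\ge(1+\sqrt5)/2$. For recent work in small genus, see~\cite{DLLP}, and for the orientation-preserving problem, see~\cite{BL}.

\subsection*{The minimising examples}
The upper bounds are due to Liechti and Strenner. For every $k\ge2$, they realise the polynomials of Theorems~\ref{exact} and~\ref{nonor} by a Dehn twist followed by a rotation~\cite[Sections~2 and~3]{LS}. On $N_{2k}$, the leading homological eigenvalue is positive~\cite[Section~3]{LSP}, so the orientation of the foliation is preserved. Our contribution is the lower bound.

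\subsection*{Rectangles and Newton polytopes}
As in the work of Lanneau and Thiffeault~\cite{LT}, the Lefschetz formula expresses the characteristic polynomial through periodic orbits. We bound their periods from below using maximal rectangles, which correspond to the tetrahedra of Agol's veering triangulation~\cite{Ag,Gu}. Then we let the genus tend to infinity and obtain a polynomial in several variables, in the spirit of Farb, Leininger and Margalit~\cite{FLM}. The sharp constant comes from comparing one edge of its Newton polytope with the opposite edge.

\medskip\noindent
\textbf{Organisation.}
Section~\ref{s:lef} sets up the Lefschetz products, and Section~\ref{s:rect} contains the bounds on periods. We construct the limit polynomial in Section~\ref{s:lim} and determine it in Section~\ref{s:edge}. The theorems are proved in Section~\ref{s:min}.

\section{Periodic orbits and homology}\label{s:lef}
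Put $\sigma=1+\sqrt2$. Let $f$ be a pseudo-Anosov map of a closed surface $S$ with $\chi(S)=-n<0$. We call $f$ \emph{admissible} if its mapping torus is nonorientable, the expanded leaves are coherently oriented, and $f$ preserves their orientation. Each map considered in the theorems is admissible or has an admissible inverse.

For admissible $f$, there are flat coordinates with transition maps of the form $(x,y)\mapsto(x+c,\pm y+c')$ in which $Df=\mathrm{diag}(\lambda,\pm\lambda^{-1})$. A singular point has $2k\ge4$ horizontal rays, which alternately point left and right, and $2k$ vertical rays. The sum of $k-1$ over all singular points is~$n$.

We use the following theorem of McMullen~\cite[Theorem~5.3]{McB}: for an orientation-preserving pseudo-Anosov map with orientable foliations, one of $\pm\lambda$ is a simple eigenvalue on first cohomology, and all other eigenvalues have smaller modulus. Apply this to $f^{\pm2}$, lifted to the orientable double cover if necessary. Since $dy$ is anti-invariant on that cover, we get the next statement.

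\begin{lem}\label{dom}
The number $\lambda$ is a simple eigenvalue of $f$ on $H^1(S;\R)$, and all other eigenvalues have smaller modulus. If $S$ is nonorientable, no eigenvalue has modulus $\lambda^{-1}$.
\end{lem}

A periodic orbit of period $p$ is \emph{one-sided} if $f^p$ reverses the local orientation, and \emph{two-sided} otherwise. At a singular orbit, $f^p$ permutes the rays with some order~$q$, and we call $d=pq$ the \emph{prong period}. In the two-sided case the permutation is a rotation and $q$ divides~$k$. In the one-sided case it is a reflection fixing two horizontal rays, and $q=2$.

Let $U$ be the multiset of periods of one-sided orbits, regular or singular. Let $X$ be the multiset consisting of the periods of two-sided regular orbits and the prong periods of singular orbits. A prong period is taken $2k/q-1$ times for a two-sided orbit and $k-1$ times for a one-sided orbit. Finally, let
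\[Z(t)=\prod\bigl(1+t^p+\dots+t^{(q-1)p}\bigr),\]
the product being over the two-sided singular orbits.

Put $P(t)=\det(1-tf^*|H^1(S;\R))$ and $F(t)=P(t)/(1-t^r)$, where $r=2$ if $S$ is orientable and $r=1$ otherwise. The index of a fixed point is one minus the number of expanded rays that are fixed. Hence the Lefschetz formula for the iterates of $f$ and of $f^{-1}$ gives
\begin{equation}\label{euler}
\begin{split}
F&=Z\prod_{x\in X}(1-t^x)\prod_{u\in U}(1-t^u),\\
F^*&=Z\prod_{x\in X}(1-t^x)\prod_{u\in U}(1+t^u),
\end{split}
\end{equation}
where $F^*(t)=\eta\,t^{\deg F}F(1/t)$ and $\eta=\pm1$. Lemma~\ref{dom} implies $F\ne F^*$; in the orientable case, note that $F^*(t)=F(-t)$.

To \emph{puncture} a two-sided singular orbit means to multiply $F$ and $F^*$ by $1-t^p$. The formulas remain valid, with $\eta$ reversed, if we delete the orbit's factor from $Z$ and add one more copy of $d$ to~$X$.

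\section{Dilatation theory of maximal rectangles}\label{s:rect}
The \emph{weight} of an element $m$ of $X$ or $U$ is $w(m)=\lambda^{-m}$. This section is devoted to the following bounds. The hypothesis is chosen because $\sigma^8<1160$.

\begin{prop}\label{weights}
Let $f$ be admissible with $n\ge4$ and $\lambda^{4n}\le1160$. For $x\in X$ and $u\in U$, the following hold.
\begin{enumerate}
\item[(a)] We have $w(x)<0.61$ and $w(u)<0.98$. If $x$ is singular, then $w(x)\le\frac12$.
\item[(b)] If two elements of $X$ have weight at least $0.414$, their weights sum to at most $1$.
\item[(c)] If $w(u)>\frac12$, then $w(x)\le\frac12$.
\item[(d)] We have $w(u)w(x)<0.414$.
\item[(e)] At most three elements of $U$ have weight at least $0.64$.
\item[(f)] If $x$ is regular, $w(x)\ge0.414$ and $w(u)\ge0.585$, then the period of some other regular orbit divides $2x$.
\end{enumerate}
\end{prop}

\subsection{A formula for the dilatation}
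We work in the universal cover of $S$, with the group $G$ of all lifts of powers of~$f$. A \emph{rectangle} is a closed flat rectangle with horizontal and vertical sides and no singular point in its interior. No two lifts of periodic points are joined by a horizontal or vertical segment. So a maximal rectangle has exactly one singular point in the interior of each side. If its horizontal extent is $[0,W]$ and the singular points on its horizontal sides have abscissas $\alpha<\beta$, put
\[J(R)=\frac W\beta\cdot\frac W{W-\alpha}.\]

The stabiliser in $G$ of a ray issuing from a lift of a periodic point is generated by a lift of some $f^m$ with $m>0$. We call $\lambda^{-m}$ the \emph{weight} of the ray. A horizontal ray is \emph{one-sided} if this generator exchanges its sides.

\begin{lem}\label{product}
The product of $J(R)$ over all maximal rectangles modulo $G$ is $\lambda^V$, where $V\le4n$ is the number of vertical rays at singular points of~$S$.
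\end{lem}

\begin{proof}
Fix a vertical ray from a singular point $s$. For $\tau>0$, take the widest rectangle of height $\tau$ which contains the initial segment of length~$\tau$. Its width is a decreasing step function of~$\tau$. The jumps correspond to the maximal rectangles of this form, and the ratio of each jump is the factor of $J$ belonging to~$s$. If the ray has period $d$ on $S$, the ratios over one period multiply to~$\lambda^d$. Now multiply over all rays modulo $G$, and note that $2k\le4(k-1)$.
\end{proof}

For a periodic orbit, let $\Phi=\prod J(R)^{\mu(R)}$, where $R$ runs over the maximal rectangles modulo $G$ and $\mu(R)$ counts the lifts of points of the orbit in~$R$. Put
\[\phi(w)=\frac1{w(1-\sqrt w)^2}.\]
We have $\phi\ge16$, and $\phi$ increases on $[\frac14,1)$.

\begin{lem}\label{stair}
We have $\Phi\ge\phi(w)^2$ for a two-sided regular orbit of weight~$w$, and $\Phi\ge\phi(w^2)$ for a one-sided regular orbit of weight~$w$. For a singular orbit whose prong period has weight~$w$, we have $\Phi\ge w^{-2}\phi(w)^2$.
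\end{lem}

\begin{proof}
Let $o$ be a lift of a point of the orbit, and let $\varrho$ be a horizontal ray from~$o$. The \emph{staircase} of $\varrho$ consists of the singular points $s$ such that $o$ and $s$ are opposite corners of a rectangle with a side on~$\varrho$. Let $a$ be the abscissa of $s$, measured along~$\varrho$. Among the abscissas of staircase points, let $a^+$ be the next larger one on the same side of $\varrho$, let $a'$ be the next larger one on either side, and let $a^-$ be the next smaller one on the opposite side.

Follow the vertical ray from $s$ towards $\varrho$, as in Lemma~\ref{product}. On arrival at $\varrho$, the rectangle has horizontal extent $[-l,a^+]$ for some $l>0$. It then contains $o$ up to and including the jump caused by the point with abscissa~$a^-$. After that jump its extent is $[a^-,a']$. These jumps contribute
\begin{equation}\label{three}
\frac{l+a^+}{a^+}\cdot\frac{a^+}{a'}\cdot\frac{a'}{a'-a^-}
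\end{equation}
to $\Phi$. We multiply over all $s$ modulo the stabiliser of~$o$.

Suppose that $\varrho$ has weight $v$. Over one period, $\prod a^+/a=v^{-2}$ and $\prod a'/a=v^{-1}$, so the second factors give~$v^{-1}$. If $\varrho$ is two-sided, then $a^-\ge va'$ and there are at least two points per period. If it is one-sided, then $a^-\ge v^2a'$ and there are $j\ge1$ points per period. So the last two factors give at least
\begin{equation}\label{hor}
v^{-1}(1-v)^{-2}\qquad\text{or}\qquad v^{-1}(1-v^2)^{-j},
\end{equation}
respectively.

We group the first factors by the vertical ray from $o$ adjacent to the quadrant of~$s$. Let $v$ now be the weight of this ray, and let $[-l,r]$ be the extent of the widest rectangle of height $\tau$ along it. As $\tau$ grows, each drop of $r$ yields the factor $1+l/r$ and each drop of $l$ yields $1+r/l$, evaluated just before the drop. A drop multiplies $r$ or $l$ by at least~$v$. A drop of $r$ followed immediately by a drop of $l$ therefore gives at least
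\begin{equation}\label{ver}
(1+l/r)(1+vr/l)\ge(1+\sqrt v)^2.
\end{equation}

Thus one vertical and one two-sided horizontal ray of weight $w$ give $\phi(w)$. Two one-sided rays of weight $\sqrt w$ may replace the two-sided one. Modulo $G$, the number of vertical rays is two for a two-sided regular orbit, one for a one-sided regular orbit, and at least two for a singular orbit. In the singular case, the jumps along the vertical rays from $o$ itself contribute at least $w^{-2}$ more.
\end{proof}

\subsection{Rectangles containing several periodic points}
For $x\in X$, let $\RR(x)$ be the set of maximal rectangles containing a lift of a point of the corresponding orbit. For $u\in U$, let $\RR(u)$ be the set of maximal rectangles whose interior contains an open initial segment of a one-sided ray of the orbit. The \emph{cost} $c(\cdot)$ is the product of $J$ over $\RR(\cdot)$ modulo~$G$. By Lemma~\ref{product}, the costs of disjoint sets multiply to at most $\lambda^{4n}$.

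\begin{lem}\label{link}
Assume $\lambda<(1+\sqrt5)/2$. Let $x\in X$, $y\in X\sqcup U$ and $u\in U$.
\begin{enumerate}
\item If $x,y$ belong to different orbits and $w(x)+w(y)>1$, then $\RR(x)$ and $\RR(y)$ are disjoint. The same holds for two elements of $U$ of weight at least $0.62$.
\item If $w(x)\ge0.39$, no rectangle contains three lifts of points of the orbit of~$x$. If $w(x)>\frac12$, none contains two.
\item If $w(u)>\frac12$, then $c(u)\ge3.5$. If $w(u)\ge0.62$, then $c(u)\ge6.75$, and $c(u)\ge\phi(w(u)^2)$ if in addition $u$ is regular.
\item Let $x$ be regular, $w=w(x)$ and $w'=w(y)$. Suppose that $x,y$ belong to different orbits and $\RR(x)$ meets $\RR(y)$, or that $y=x$ and some rectangle contains two lifts. Then the orbit of $x$ satisfies
\[\Phi\ge\phi(w)^2\,\frac{1+w/\kappa}{(1+\sqrt w)^2},\qquad\text{where }\kappa=\frac{1-w-w'}{w'}>0.\]
\end{enumerate}
\end{lem}

\begin{proof}
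Given two or three lifts of periodic points in a rectangle, trim it so that the outer two lie on its vertical sides. Then extend it vertically as far as possible. After rescaling we obtain $R=[0,1]\times K$, with singular points $t$ and $b$ in the interiors of its horizontal sides. We also write $t,b$ for their abscissas.

Let $o$ be one of the given points, with abscissa~$c$. Let $g\in G$ fix $o$ and the horizontal rays from $o$ that meet $R$, and let it expand by $1/w>1$. The abscissas which $g$ sends into $(0,1)$ form the interval $I=(c-wc,\,c-wc+w)$. Neither $t$ nor $b$ is interior to $gR$, so $gK\subset K$. Neither $gt$ nor $gb$ is interior to~$R$. This has two consequences.
\begin{itemize}
\item If $g$ preserves the vertical direction, then neither $t$ nor $b$ lies in $I$, unless it is $o$ itself.
\item If $g$ reverses it, then at most one of $t,b$ lies in $I$, and $g$ maps that point to the other one.
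\end{itemize}
The intervals of the outer points are $(0,w)$ and $(1-w',1)$. If one of the two elements preserves the vertical direction, it follows that $w+w'\le1$. Suppose both reverse it and $w+w'>1$. Up to exchanging $t$ and $b$, we then have
\begin{equation}\label{tight}
t=wb,\qquad 1-b=w'(1-t),\qquad b\ge w,\qquad t\le1-w'.
\end{equation}
So $w^2+w'\le1$, which fails for $w,w'\ge0.62$. This proves (1) and the second part of~(2).

For the first part of (2), start from three lifts with consecutive abscissas $0<c<1$ in a rectangle. Then $w\le c\le1-w$, since otherwise the element fixing an outer point would produce another lift in between. As $(1-w)^2<w$, the three intervals cover $(0,1)$, which is impossible.

For (3), put $w=w(u)>\frac12$. If a rectangle belongs to $\RR(u)$ on account of two lifts, then \eqref{tight} gives $w<0.62$, $t=w/(1+w)$ and $b=1/(1+w)$. Suppose $u$ is regular. The interval of a third lift in between would contain $t$ or $b$, and its element would have to act on that abscissa as one of the outer elements does. This is impossible, so $c(u)\ge\sqrt{\Phi}\ge4$. If $w\ge0.62$, then $c(u)=\Phi$.

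Suppose $u$ is singular. The last two factors of~\eqref{three}, for the two one-sided rays, come from rectangles in~$\RR(u)$. If no rectangle is counted twice, \eqref{hor} gives $c(u)\ge w^{-2}(1-w^2)^{-2}\ge6.75$. Otherwise both staircases have consecutive abscissas $1$ and $1/(1+w)$. If one of them had $j=1$, a power of $\lambda$ would be the golden ratio. By Lemma~\ref{dom}, $\lambda$ would then be a unit of $\mathbf Q(\sqrt5)$, contrary to our assumption. So $j\ge2$ for both rays. No rectangle is counted more than twice, whence $c(u)\ge w^{-1}(1-w^2)^{-2}\ge3.5$.

For (4), place the lift of $x$ at abscissa $1$, so that $t,b\le1-w$. Let $g$ be the element fixing the other point. One of $gt,gb$ has height in the interior of $K$, so its abscissa lies in $(1,1+\kappa]$. At this height, one vertical ray from the lift of $x$ has $l\ge1$ and $r\le\kappa$. The preceding drop of $r$ yields a factor of at least $1+w/\kappa$, which we use instead of~\eqref{ver}.
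\end{proof}

\subsection{A proof of Proposition~\ref{weights}}
In each part we assume the contrary and find disjoint sets of total cost greater than $1160$. We use Lemmas~\ref{stair} and~\ref{link} throughout. In particular, $c(x)=\Phi$ if $w(x)>\frac12$, and $c(x)\ge\sqrt\Phi$ if $w(x)\ge0.39$.

(a) We have $\phi(0.61)^2>1168$ and $w^{-2}\phi(w)^2\ge(27/4)^4>2000$ for all~$w$. This gives the claims on~$x$. A singular $u$ thus has $w(u)^2\le\frac12$. For regular $u$, use $\phi(0.98^2)>2000$.

(b) The heavier element is regular by (a). The total cost is at least $16^2\cdot16$.

(c) The total cost is at least $3.5\,\phi(\frac12)^2>1800$.

(d) By (a) and (c), we would have $0.414\le w(x)\le\frac12$ and $w(u)\ge0.828$. So $u$ is regular, $c(u)\ge49$, and the two sets are disjoint. If $x$ is singular, then $c(x)\ge(27/4)^2>45$. Let $x$ be regular. If $w(x)\le0.48$, then $c(u)\ge\phi(0.8625^2)>71$ and $c(x)\ge\phi(0.414)>18.9$. If $w(x)>0.48$, then either $c(x)=\Phi\ge256$, or Lemma~\ref{link}(4) applies with $\kappa\le\frac1{12}$ and gives $c(x)\ge18.9\sqrt{2.3}>28$. In all cases $c(u)c(x)>1160$.

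(e) We have $6.75^4>2000$.

(f) Put $w=w(x)$. Suppose first that no rectangle contains two lifts of points of the orbit of~$x$. Then $c(x)=\Phi\ge\phi(0.414)^2>360$. If $\RR(x)$ and $\RR(u)$ are disjoint, the total cost exceeds $360\cdot3.5=1260$. Otherwise Lemma~\ref{link}(4) applies with $\kappa<0.002$, and $c(x)>360\cdot50$.

So two lifts are the corners $(0,0)$ and $(1,1)$ of a rectangle. Let $g,g'$ be the corresponding lifts of~$f^x$. Then $g'g$ fixes the interior point $(\frac w{1+w},\frac1{1+w})$. By Lemma~\ref{link}(2), this point belongs to another orbit. \qed

\section{The limit polynomial}\label{s:lim}
In this section and the next, $f_i$ is a sequence of admissible maps with $n_i\to\infty$ and $\limsup\lambda_i^{n_i}\le\sigma^2$. We fix a nonprincipal ultrafilter on the indices. Limits and the words ``almost all'' refer to it, and we usually omit the index~$i$. Our aim is the following statement.

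\begin{prop}\label{silver}
For almost all $i$, there is exactly one singular orbit, and there are coprime $a,b>2$ such that
\[F=1-t^a-t^b-t^{a+b}\]
in one of the following two situations:
\begin{enumerate}
\item[(I)] the singular orbit has been punctured, and $q=k$, $d=a+b$;
\item[(II)] nothing has been punctured, and $k=2$, $p=n=a+b$.
\end{enumerate}
\end{prop}

\subsection{A fixed graph}
Take the standard Markov partition: draw unit segments on all vertical rays at singular points, extend the horizontal rays until they meet these segments, and prolong the vertical segments until they meet the horizontal ones. There are $D=O(n)$ rectangles. Regular periodic orbits correspond bijectively to the primitive closed walks of the transition graph, apart from the walks which code singular orbits. The lengths of the latter are the prong periods. By Proposition~\ref{weights}(a), the numbers of singular orbits and of these exceptional walks are bounded.

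A primitive nonnegative integer matrix of size $D$ and spectral radius $\lambda$ has entry sum at most $\lambda^D+D-1$, by Ham and Song~\cite{HS}. Suppress all vertices with one incoming and one outgoing edge. For almost all $i$, we then obtain the same strongly connected graph $\Gamma$, with varying integer edge lengths.

Let $H$ be the subgroup of the ultrapower of $\Z$ generated by these lengths, by $n$, and by the periods of the singular orbits. It is free abelian of finite rank. Define the \emph{length} $\ell\colon H\to\R$ by $\ell(m)=\lim m_i/n_i$. The periods of closed walks in $\Gamma$ and of singular orbits now define \emph{classes} in~$H$.

We puncture the singular orbits with $\ell(p)=0$. They are two-sided by Proposition~\ref{weights}(a). For the other singular orbits, $k$ and $q$ are bounded, hence constant for almost all~$i$. From now on $X$ and $U$ denote the resulting multisets of classes. A class $m$ has limit weight at least $\sigma^{-2\ell(m)}$, and $\sigma^{-0.786}>\frac12$. So Proposition~\ref{weights} translates as follows.

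\begin{enumerate}
\item[(L1)] Elements of $X$ have length at least $0.28$, prong periods at least $0.393$, and elements of $U$ at least $0.01$.
\item[(L2)] At most one element of $X$ is shorter than $0.393$. Three elements of $X$, not all the same, have total length greater than $1$.
\item[(L3)] If an element of $U$ is shorter than $0.393$, no element of $X$ is.
\item[(L4)] We have $\ell(u)+\ell(x)>\frac12$ for $u\in U$ and $x\in X$.
\item[(L5)] At most three elements of $U$ have length at most $\frac14$.
\item[(L6)] If $x\in X$ is regular with $\ell(x)\le\frac12$, and some $u\in U$ has $\ell(u)\le0.3035$, then the class of another orbit lies on the ray through~$x$.
\end{enumerate}
For the second part of (L2), note that otherwise the heaviest of the three has weight above $0.555$ and the others have weight above $0.171/0.61^2>0.45$, contradicting~(b).

The series $F$ has boundedly many terms of degree at most $2n$, with bounded coefficients, by~\eqref{euler}. It is a polynomial for almost all~$i$. This is clear if an orbit has been punctured, since $r$ divides its period. Otherwise the coefficients of $P/(1-t^r)$ are $r$-periodic beyond degree $n$, so they vanish there.

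We thus obtain $F,F^*\in\Z[H]$ satisfying~\eqref{euler}. Write $F=A-B$ and $F^*=A+B$, and denote coefficients by subscripts. If $e\in H$ is the degree, then $\ell(e)=1$, $B\neq0$, and
\begin{equation}\label{sym}
A_{e-\gamma}=\eta A_\gamma,\qquad B_{e-\gamma}=-\eta B_\gamma .
\end{equation}
Summing over the singular orbits, we have
\begin{equation}\label{class}
e=\sum\theta_jd_j,
\end{equation}
where $\theta_j=k_j/q_j$ for a punctured orbit and $\theta_j=(k_j-1)/q_j$ otherwise. In particular, for each exponent $\zeta$ of $Z$, the class $e-\zeta$ is a nonnegative combination of the~$d_j$.

\subsection{An inequality for edges}
Let $C\subset H\otimes\R$ be the polyhedral cone spanned by the classes of closed walks. The length is positive on $C\setminus\{0\}$. The centrally symmetric polytope $\Pi=C\cap(e-C)$ contains the exponents of $F$, $F^*$ and~$Z$. Its dimension is at least two. Indeed, otherwise almost every $F_i$ would be a polynomial in a proper power of $t$, contradicting Lemma~\ref{dom}.

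So $\Pi$ has a vertex $v\neq0$ with $\ell(v)\le\frac12$. A descending edge path from $v$ ends with an edge at $0$ of length at most~$\ell(v)$. Fix any edge at $0$ of length at most~$\frac12$. It spans an extreme ray $\varrho$ of~$C$. Choose $\nu\colon H\to\Z$ which is nonnegative on $C$ and vanishes there exactly on~$\varrho$. Then $\nu(e)>0$. Put
\[E(t)=\sum_{\gamma\in\varrho}F_\gamma t^{\ell(\gamma)},\qquad
\Psi(\xi)=\sum_\gamma F_\gamma\sigma^{-2\ell(\gamma)}\xi^{\nu(\gamma)},\]
and define $E^*$ from $F^*$ in the same way as~$E$.

\begin{lem}\label{edge}
We have $\Psi(1)\ge0$ and $|E^*(\sigma^2)|\le\sigma^2E(\sigma^{-2})$. If the two sides are equal and nonzero, then $\nu(e)$ divides $\nu(\gamma)$ for the class $\gamma$ of every closed walk.
\end{lem}

\begin{proof}
Let $M(s,\xi)$ be the adjacency matrix of $\Gamma$ in which an edge of class $m$ has weight $\exp(-s\ell(m))\xi^{\nu(m)}$. The spectral radius of $M(s,1)$ decreases strictly in~$s$. It equals $1$ at $s=\lim n\log\lambda\le2\log\sigma$. For $s>0$ and $|\xi|\le1$, the corresponding value of $F$ differs from $\det(1-M(s,\xi))$ by finitely many nonvanishing factors coming from the singular orbits. These factors are positive for $\xi\in[0,1]$.

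For $s>2\log\sigma$, this value is therefore a polynomial in $\xi$ with no zero in the closed unit disc, and it is positive on $[0,1]$. So the modulus of its coefficient of $\xi^{\nu(e)}$ is at most its constant term. As $s\to2\log\sigma$, these two coefficients tend to $\eta\sigma^{-2}E^*(\sigma^2)$ and $E(\sigma^{-2})$. This proves the inequalities.

In the case of equality, $\Psi$ has $\nu(e)$ roots on the unit circle. By Wielandt's part of the Perron--Frobenius theorem, $M(2\log\sigma,1)$ has spectral radius~$1$, and the roots are exactly the $\omega$ with $\omega^{\nu(\gamma)}=1$ for all closed walks. They all have the multiplicity of the root~$1$. That root is simple, since the Perron--Frobenius eigenvalue has positive derivative in~$\xi$. Hence the greatest common divisor of the $\nu(\gamma)$ is~$\nu(e)$.
\end{proof}

Put $\epsilon(l)=(1-2l)\log\sigma$, so that $\sinh\epsilon(0)=1$. The inequality of Lemma~\ref{edge} gives
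\begin{equation}\label{plus}
\Sigma:=\sum_{\gamma\in\varrho}\bigl(B_\gamma\cosh\epsilon(\ell(\gamma))-A_\gamma\sinh\epsilon(\ell(\gamma))\bigr)\le0.
\end{equation}
If $E=E^*$, it also gives
\begin{equation}\label{minus}
\sum_{\gamma\in\varrho}F_\gamma\cosh\epsilon(\ell(\gamma))\ge0.
\end{equation}

\section{Dilatation theory of a short edge}\label{s:edge}
We keep the edge fixed above. Let $X'$, $U'$ and $Z'$ be the parts of $X$, $U$ and $Z$ on~$\varrho$. We identify classes on $\varrho$ with their lengths. Then $E$ and $E^*$ are given by~\eqref{euler} with $X',U',Z'$, and $E$, $E^*$ and $Z'$ have degree at most~$\frac12$.

By (L1), a nontrivial factor of $Z'$ has $qp\ge0.393$, hence degree $(q-1)p>0.196$. So there are at most two such factors. If there are two, each has degree at most $0.304$, one has $q=2$, and the other has $q\le4$.

\begin{lem}\label{hasU}
The multiset $U'$ is not empty.
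\end{lem}

\begin{proof}
Suppose that it is empty, so that $E=E^*$.

\emph{Case 1: $X'$ is infinite.} Then $E$ is not a product of cyclotomic polynomials, as the exponents in an expansion $\prod(1-t^m)^{c_m}$ are unique. By Kronecker's theorem, and Pringsheim's theorem applied to $\log(Z'/E)$, it has a root in $(0,1)$.

Suppose that a factor of $Z'$ has $p<0.17$. Then $q\ge3$, so the rest $Z''$ of $Z'$ has degree at most $0.238$. By (L1) and (L2), two elements of $X'\sqcup\{qp\}$ have total length at least $0.673$. Hence $(1-t^p)E$, which has degree less than $0.67$, equals $Z''$ minus terms of length at least $0.28$. It has one sign change but two positive roots, contradicting Descartes' rule.

So every factor has $p\ge0.17$, and $Z'(1)\le4$. Write $E=Z'-Y$, where $Y$ has nonnegative integer coefficients and exponents in $[0.28,\frac12]$. The mean exponent of $Z'$ is at most $\frac14$, so $Z'(t)\ge Z'(1)t^{1/4}$ on $(0,1)$. The root of $E$ now forces $Y(1)\ge Z'(1)+1$. The sum in~\eqref{minus} is therefore at most
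\[(\cosh\epsilon(0)-1)+3(\cosh\epsilon(0.17)-1)-1<0.415+0.525-1<0,\]
a contradiction.

\emph{Case 2: $X'$ is finite.} Comparing degrees and using (L1), we see that $\varrho$ carries a single orbit, which is regular. So $E=1-t^x$ with $\ell(x)\le\frac12$. We claim that
\begin{equation}\label{short}
2\ell(u)+\ell(x')\le1\quad\text{for some }u\in U\text{ and }x'\in X.
\end{equation}

If $\eta=1$, let $u\in U$ be shortest. Then $B_u>0$, so $B_{e-u}<0$ by~\eqref{sym}. A negative term of $B$ involves an element of $U$ and an element of~$X$. This gives~\eqref{short}.

If $\eta=-1$, then $A_{e-x}=1$. So $e-x$ is the sum of an exponent of $Z$, an even number of distinct elements of $X$, and an even number of distinct elements of~$U$. By (L2), no element of $X$ occurs. If no element of $U$ occurred either, then by~\eqref{class} the class $x$ would be a nonnegative combination of prong periods. A singular orbit would then lie on~$\varrho$. So two elements of $U$ occur, and \eqref{short} holds with $x'=x$.

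Now \eqref{short} and (L1) give $\ell(u)\le0.36$. By (L3), $\ell(x')\ge0.393$, and so $\ell(u)\le0.3035$. This contradicts (L6).
\end{proof}

\begin{lem}\label{half}
The edge has length $\frac12$, and its endpoint is the class of a closed walk. Furthermore,
\[E=1-\mu t^{1/2},\qquad E^*=1+(2-\mu)t^{1/2},\qquad\mu\in\{1,2\}.\]
If $\mu=1$, then no singular orbit lies on~$\varrho$.
\end{lem}

\begin{proof}
Let $u$ be a shortest element of $U'$. Its length $a$ is at most $\frac12$, since it occurs in $E^*-E$. Let $b\le\infty$ be the least length in~$X'$. By (L4), $a+b>\frac12$.

A \emph{monomial} is a term in the expansion of $Z'\prod_{v\in U'}(1+t^v)$, before collecting equal powers. It is \emph{even} or \emph{odd} according to the number of elements of $U'$ it uses. Below length $a+b$, the restriction of $B$ to $\varrho$ is the sum of the odd monomials. So no odd monomial has length in $(\frac12,a+b)$. The restriction of $A$ is the sum of the even monomials times $1-\sum_{x\in X'}t^x$, truncated at length~$\frac12$.

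We estimate $\Sigma$ from below. Consider a monomial of length $l\le\frac12$ which does not use $u$, and pair it with its product with~$t^u$. Call it \emph{bad} if it is even and $l+a>\frac12$. A bad monomial has $l\ge b$ and contributes $-\sinh\epsilon(l)$. Every other pair contributes at least $1-\sinh\epsilon(l)\ge0$. The pair of the constant monomial contributes $\cosh\epsilon(a)-1$. The terms involving $X'$ contribute nonnegatively, and the term $-t^b$ compensates for one bad monomial.

\emph{Case 1: $a<0.393$.} By (L3), $b\ge0.393$. So a bad monomial costs less than $0.19$, while any other monomial with $l\ge0.196$ gains more than $0.43$.

If a bad monomial uses elements of $U'$, delete the shortest one. Its length is at most $\frac14$, and we obtain an odd monomial of length at least $0.196$. By (L5), each odd monomial arises at most twice in this way.

The other bad monomials are terms of $Z'$ with length in $[0.393,\frac12]$. Their number exceeds the number of terms with length in $[0.196,0.393)$ by at most one. This is clear when the exponents of $Z'$ form one arithmetic progression. If $Z'$ has two factors, the description at the start of this section gives at most two terms in the first interval and at least one in the second.

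All costs are thus compensated, and $\Sigma\ge\cosh\epsilon(a)-1>0$. This contradicts~\eqref{plus}.

\emph{Case 2: $a\ge0.393$.} Bad monomials are now terms of $Z'$ of length at least $0.28$. Suppose there are two. By the symmetry of $Z'$, some factor has $p\le0.22$, so some term has length in $[0.14,0.28)$. That term is not bad, whence $a\le0.36$, a contradiction.

So there is at most one bad monomial, and $\Sigma\ge\cosh\epsilon(a)-1$. By~\eqref{plus}, we have $a=\frac12$ and equality in all estimates. Thus $u$ is the only element of $U'$ of length at most~$\frac12$. A nonconstant term of $Z'$, if there is one, is cancelled by~$-t^b$. All remaining nonconstant terms of $A$ on $\varrho$ are negative and have length~$\frac12$. This gives the formulas with $\mu\ge1$, and $E(\sigma^{-2})\ge0$ gives $\mu\le2$.

If $\mu=2$, the endpoint belongs to $X'$, so it is the class of a closed walk. If $\mu=1$, then $U'=\{u\}$ and $Z'\prod_{x\in X'}(1-t^x)=1$. Uniqueness of product expansions, applied to the largest $qp$, gives $Z'=1$ and then $X'=\emptyset$. So $\varrho$ carries no singular orbit, and $u$ is regular.
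\end{proof}

\subsection{A proof of Proposition~\ref{silver}}
By Lemma~\ref{half}, no nonzero vertex of $\Pi$ is shorter than~$\frac12$. By symmetry, all vertices other than $0$ and $e$ have length~$\frac12$. So Lemma~\ref{half} applies to every edge at~$0$, and for each of them equality holds in Lemma~\ref{edge}.

Let $u,u'$ be the endpoints of two such edges, with constants $\mu,\mu'$, and let $\nu$ belong to the first edge. Since $0<\nu(u')\le\nu(e)$, Lemma~\ref{edge} gives $\nu(e-u')=0$. Hence $e=u+u'$. It follows that there are only two edges at $0$, and $\Pi$ is the parallelogram spanned by $u$ and~$u'$. By~\eqref{sym}, $-\mu'=\eta(2-\mu)$, so $\mu=\mu'=1$ and $\eta=-1$.

By Lemma~\ref{edge} for both edges, a closed walk with class in the plane of $\Pi$ has class in $\N u+\N u'$. By~\eqref{class} and Lemma~\ref{half}, each prong period is $\alpha u+\beta u'$ with integers $\alpha,\beta\ge1$. We have $\theta_j\ge\frac12$, and $\theta_j\ge1$ for a punctured orbit. So~\eqref{class} leaves these possibilities:
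\begin{itemize}
\item one singular orbit, punctured, with $q=k$ and $d=e$;
\item one singular orbit, not punctured, with $k=2$ and $p=e$;
\item one or two singular orbits, not punctured, with $q=2$ and $p=e/2$.
\end{itemize}
Thus the only possible exponents of $A$ and $B$ are $0,u,u',e$ and $e/2$. The coefficients $A_{e/2}$ and $B_{e/2}$ count the two-sided and the one-sided singular orbits of period $e/2$. The first vanishes because $\eta=-1$. The second vanishes because $\Psi(1)\ge0$ and $1-2\sigma^{-1}-\sigma^{-2}=0$.

This excludes the third possibility and shows $F=1-t^u-t^{u'}-t^{u+u'}$. For almost all $i$, the integers $a,b$ representing $u,u'$ are large. They are coprime by Lemma~\ref{dom}. \qed

\section{Minimal dilatations}\label{s:min}
It remains to find the surfaces on which the polynomials of Proposition~\ref{silver} occur. The dependence on the parity of the genus comes from the following fact.

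\begin{lem}\label{nolift}
Let $L$ be an affine map of the torus with characteristic polynomial $x^2-2x-1$ which exchanges two points $Q,Q'$. Then $L$ does not lift to a double cover branched exactly over $Q$ and~$Q'$.
\end{lem}

\begin{proof}
Take a fixed point as origin. Since $L^2-1=2L$, all fixed points of $L^2$ are $2$-torsion points. In particular $Q+Q'\ne0$. The four double covers are obtained by slitting along straight segments from $Q$ to $Q'$, and they correspond bijectively to the four midpoints. An invariant cover gives a fixed point $R$ with $2R=Q+Q'\neq0$, which is impossible.
\end{proof}

\begin{prop}\label{rigid}
Situation \textup{(II)} of Proposition~\ref{silver} does not occur. In situation \textup{(I)}, the number $p$ of singular points divides $a+b$, and $4$ divides $p$ whenever it divides $a+b$.
\end{prop}

\begin{proof}
Let $M$ be the mapping torus of $f$, with the singular orbit blown up to a boundary torus in situation~(I). Put $H_M=H_1(M;\Z)/\text{torsion}$. In situation~(II), $P(1)=0$, so $H_M$ has rank at least two. In situation~(I), the action on the first homology of the punctured surface has polynomial $(1-t)F$, while $P(1)\ne0$. So $H_M$ has rank two, and a loop around a puncture is nonzero in it.

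\emph{Step 1: a smaller fibre.} By~\eqref{euler}, exactly two closed orbits in $M$ have period less than $a+b$. They are one-sided, of periods $a$ and~$b$. Let $u,u'\in H_M$ be their classes. For a generic unitary character $\omega$ of $H_M$, twist the factor of each closed orbit in~\eqref{euler} by~$\omega$. By the Lefschetz formula with local coefficients, the resulting product $F_\omega$ is the polynomial of $f$ on twisted first cohomology. This has dimension $a+b$, so
\[F_\omega=1-\omega(u)t^a-\omega(u')t^b+c\,t^{a+b}.\]
Poincar\'e duality gives $c\,F^*_{\bar\omega}(t)=t^{a+b}F_\omega(1/t)$. Comparing the coefficients of $t^b$ yields $c=-\omega(u+u')$.

So the product over closed orbits, taken in the completed group ring of $H_M$, equals $1-t^u-t^{u'}-t^{u+u'}$. By uniqueness of product expansions, every closed orbit has class in $\N u+\N u'$. The only possible exception is the class $z$ of the singular orbit in situation~(II), where cancellation can occur. However, $2z\in\N u+\N u'$ has period $2(a+b)$, which forces $z=u+u'$. In the same way, the boundary orbits in situation~(I) have class $u+u'$.

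We now use Fried's theory of cross-sections~\cite{Fr79,Fr82}: the closed orbits of a pseudo-Anosov suspension flow generate the first homology, and a primitive integral class which is positive on all of them is dual to a connected cross-section with pseudo-Anosov return map. So $u,u'$ is a basis of~$H_M$. The class $\psi$ with $\psi(u)=\psi(u')=1$ gives a return map $f'$ with $F=1-2t-t^2$. It preserves an orientation of its expanded leaves, because the flow does.

\emph{Step 2: situation \textup{(II)}.} The map $f'$ exchanges two singular points with $k=2$, so its surface has Euler characteristic~$-2$. It has the eigenvalue $-\sigma^{-1}$. By Lemma~\ref{dom} the surface is $S_2$, and the characteristic polynomial is $(x^2-1)(x^2-2x-1)$.

Let $W\subset H^1(S_2;\Z)$ be the primitive sublattice belonging to the second factor. Its real span is that of $dx$ and~$dy$. Integration gives a branched cover of the torus $\mathrm{Hom}(W,\R/\Z)$, of some degree $m\ge2$, which semiconjugates $f'$ to an affine map. The cup product on $W$ is $m$ times a unimodular form. Hence $H^1(S_2;\Z)$ projects orthogonally onto $\frac1mW$. The operator $f'^2-1$ kills $W^\perp$ and equals $2f'$ on~$W$. Thus $\frac2mW\subset W$, and $m=2$. This contradicts Lemma~\ref{nolift}.

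\emph{Step 3: situation \textup{(I)}.} The map $f'$ has no interior singular point. Its punctures have $2\psi(u+u')=4$ horizontal rays in total, an even number at each. Filling the punctures gives $N_3$, the Klein bottle or the torus. The first two carry no pseudo-Anosov or Anosov map. So $f'$ is a map $L$ as in Lemma~\ref{nolift}, punctured at $Q$ and~$Q'$.

A loop around $Q$ has class $j(u-u')$ for some $j\in\Z$. If $j$ were odd, the homomorphism $H_M\to\Z/2$ with $u\mapsto1$ and $u'\mapsto0$ would define a cover excluded by Lemma~\ref{nolift}. So $j$ is even. This loop and a boundary orbit generate the homology of the boundary torus. Therefore $p=\gcd(a+b,\,j(a-b))$. If $4$ divides $a+b$, then $a-b$ is even, and $4$ divides~$p$.
\end{proof}

\begin{thm}\label{gap}
There are $\varepsilon>0$ and $n_0$ with the following property. If $f$ is admissible, $n\ge n_0$ and $\lambda^n\le\sigma^2+\varepsilon$, then $\lambda$ is the largest real root of $x^{a+b}-x^a-x^b-1$ for some coprime $a,b>2$, and
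\begin{enumerate}
\item either $S=N_g$ with $g$ even, and $a+b=g-1$,
\item or $S=S_g$ with $g$ odd, and $a+b\in\{2g,2g+2\}$.
\end{enumerate}
\end{thm}

\begin{proof}
Otherwise there is a sequence of counterexamples as in Section~\ref{s:lim}. By Propositions~\ref{silver} and~\ref{rigid}, almost all of them are in situation~(I). Then $a+b=n+p$, and $(1-t^p)/(1-t^r)$ divides~$F$. A root of $F$ on the unit circle satisfies $t^b=(1-t^a)/(1+t^a)\in i\R$. Hence $t^a=-t^b=\pm i$, and so $t=\pm i$.

If $S=N_g$, it follows that $p=1$ and $a+b=g-1$. If $a$ and $b$ were both odd, $-\lambda^{-1}$ would be an eigenvalue, contradicting Lemma~\ref{dom}. So $g$ is even.

If $S=S_g$, it follows that $p\in\{2,4\}$, with $a+b=2g$ or $a+b=2g+2$, respectively. By Proposition~\ref{rigid}, $4$ divides $a+b$ exactly in the second case. So $g$ is odd in both cases.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{limits}, \ref{exact} and~\ref{nonor}]
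The largest real root $\lambda$ of $x^{a+b}-x^a-x^b-1$ is determined by
\[\sinh\Bigl(\frac{a+b}2\log\lambda\Bigr)=\cosh\Bigl(\frac{a-b}2\log\lambda\Bigr).\]
It decreases with $a+b$ and increases with $|a-b|$. Moreover, $\lambda^{a+b}\to\sigma^2$ if $a+b\to\infty$ and $a-b$ is bounded.

The examples of Liechti and Strenner have $(a,b)=(2k-1,2k+1)$ on $S_{2k-1}$ and $(a,b)=(k-1,k)$ on~$N_{2k}$. For large $k$, Theorem~\ref{gap} therefore applies to the minimisers on these surfaces. Among the pairs it allows, these two give the smallest roots. This proves the exact formulas and the two limits.

On $S_{2k}$ and $N_{2k+1}$ with $k$ large, Theorem~\ref{gap} gives $\lambda^n>\sigma^2+\varepsilon$ for every admissible map. This proves both strict inequalities for the lower limits. Finally, for large $k$,
\[\drev(S_{2k})^{4k-2}>\sigma^2+\varepsilon>\drev(S_{2k-1})^{4k-2}.\qedhere\]
\end{proof}

\end{document}
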